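\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand\nc{\newcommand}
\nc{\BC}{\mathbb C}\nc{\BN}{\mathbb N}\nc{\BZ}{\mathbb Z}\nc{\BT}{\mathbb T}
\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}
\nc{\CI}{\mathcal I}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}
\nc{\CO}{\mathcal O}\nc{\CS}{\mathcal S}\nc{\CT}{\mathcal T}\nc{\CV}{\mathcal V}
\nc{\CZ}{\mathcal Z}
\nc{\fg}{\mathfrak g}\nc{\fp}{\mathfrak p}\nc{\fE}{\mathfrak E}\nc{\fL}{\mathfrak L}
\nc{\fM}{\mathfrak M}\nc{\fU}{\mathfrak U}\nc{\ssl}{\mathfrak{sl}}
\nc{\ba}{\mathbf a}\nc{\bb}{\mathbf b}\nc{\be}{\mathbf e}\nc{\bff}{\mathbf f}
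\nc{\bh}{\mathbf h}\nc{\bp}{\mathbf p}\nc{\bt}{\mathbf t}\nc{\bu}{\mathbf u}
\nc{\bw}{\mathbf w}\nc{\bx}{\mathbf x}\nc{\by}{\mathbf y}\nc{\bz}{\mathbf z}
\nc{\bB}{\mathbf B}\nc{\bpsi}{\boldsymbol\psi}
\nc{\sa}{\mathsf a}\nc{\sd}{\mathsf d}\nc{\sL}{\mathsf L}\nc{\sM}{\mathsf M}
\nc{\eps}{\varepsilon}\nc{\ev}{\mathrm{ev}}\nc{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title[Dimensions of irreducible representations at roots of unity]
{Dimensions of irreducible representations of the RTT form of $U_v(L\fg)$ at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dimensions of all finite-dimensional irreducible representations, with
arbitrary central character, of the RTT (De Concini-Kac) form of a simply-laced quantum
loop algebra at an odd root of unity. The answer is a Kazhdan-Lusztig type formula whose
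only input is the Betti numbers of cyclic quiver varieties.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary}
\

The algebra $U_v(L\ssl_n)$ has two mutually dual integral forms, the Lusztig form and the
RTT form~\cite{t2}. They produce two different algebras when $v$ is set to a root of unity
of odd order $\ell$, and the same happens for any simple Lie algebra $\fg$. On the Lusztig
side, the finite-dimensional irreducible representations were classified in~\cite{cp}, and
for simply-laced $\fg$ their characters were computed by Nakajima~\cite{n1,n2}. On the RTT
side, the algebra has a large center, and Beck and Kac~\cite{bk} found which central
characters occur. Nakajima's theorem gives the dimensions of the irreducible
representations over the trivial central character.

In this paper, we compute the dimensions over \emph{every} central character $\chi$, for
all simply-laced $\fg$ and all $\ell$ allowed in~\cite{bk}. Each of them is $\ell^n$ times
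the sum of the coefficients of a polynomial $\CL_t(W,R)$. Here $2n$ is the rank of the
Poisson structure at $\chi$, and $\CL_t(W,R)$ is given by a finite recursion of
Kazhdan-Lusztig type. This is a loop counterpart of the problem solved in~\cite{bm} for
non-restricted representations of modular Lie algebras. Non-simply-laced types are not
treated here.

\subsection{Outline of the paper}
\

$\bullet$
In Section~\ref{sec algebra}, we recall the RTT form at a root of unity and its center.
We then introduce the quantum coadjoint action, following~\cite{dckp,bk}, and the shifted
highest weight modules $L(\Psi)$.

$\bullet$
In Section~\ref{sec quiver}, we construct the polynomials $\CL_t(W,R)$, see
Theorem~\ref{KL}, and prove that they give the characters of the modules $L(\Psi)$, see
Theorem~\ref{characters}. This is the core of the paper. We apply the decomposition theorem
to certain vector bundles over cyclic quiver varieties. The resulting sheaves need not be
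locally constant along Nakajima's strata. We control them by showing that their restriction
to a stratum comes from the Fourier transform of the sheaves attached to another such
bundle, see Lemma~\ref{local model}.

$\bullet$
In Section~\ref{sec cyclic}, we induce from $L(\Psi)$ a family of irreducible
representations of dimension $\ell^n\dim L(\Psi)$.

$\bullet$
In Section~\ref{sec main}, we show that the quantum coadjoint action moves every
irreducible representation into one of these families. This yields our main result,
Theorem~\ref{Main Theorem}.

\section{Quantum loop algebra $U_v(L\fg)$ and its RTT form at roots of unity}
\label{sec algebra}

\subsection{Quantum loop algebra $U_v(L\fg)$}
\

Let $\fg$ be a simply-laced simple Lie algebra with Cartan matrix $(c_{ij})_{i,j\in I}$. We
write $i\sim j$ if $c_{ij}=-1$. The algebra $U_v(L\fg)$ is generated by the coefficients of
\[
  e_i(z)=\sum_{r\in\BZ}e_{i,r}z^{-r},\qquad f_i(z)=\sum_{r\in\BZ}f_{i,r}z^{-r},\qquad
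  \psi^\pm_i(z)=\sum_{s\geq0}\psi^\pm_{i,\pm s}z^{\mp s}.
\]
The $\psi$'s commute, $\psi^+_{i,0}\psi^-_{i,0}=1$, the Serre relations of~\cite[\S2.1]{t2}
hold, and
\begin{gather}
  (z-v^{c_{ij}}w)x_i(z)e_j(w)=(v^{c_{ij}}z-w)e_j(w)x_i(z)
  \quad\text{for } x_i=e_i,\psi^\pm_i,\label{rel e}\\
  (v^{c_{ij}}z-w)x_i(z)f_j(w)=(z-v^{c_{ij}}w)f_j(w)x_i(z)
  \quad\text{for } x_i=f_i,\psi^\pm_i,\label{rel f}\\
  [e_i(z),f_j(w)]=\frac{\delta_{ij}}{v-v^{-1}}\,\delta(z/w)\left(\psi^+_i(z)-\psi^-_i(z)\right).
  \label{rel ef}
\end{gather}
The anti-automorphism that exchanges $e_{i,r}$ with $f_{i,r}$ and fixes the $\psi$'s turns
statements about the $e$'s into statements about the $f$'s. We use it without further
mention. Define $h_{i,r}$ by
$\psi^\pm_i(z)=\psi^\pm_{i,0}\exp(\pm(v-v^{-1})\sum_{r>0}h_{i,\pm r}z^{\mp r})$, so that
$[h_{i,r},e_{j,s}]=\frac{[rc_{ij}]}{r}e_{j,r+s}$. For a Laurent polynomial
$\phi=\sum\phi_rx^r$, set $e_i[\phi]=\sum\phi_re_{i,r}$ and $f_i[\phi]=\sum\phi_rf_{i,r}$.

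\subsection{RTT form $\fU_\eps$ and its center}
\

Fix an odd integer $\ell>1$. As in~\cite[(2.1.1)]{bk}, we assume that $\ell$ is prime to
$m+1$ in type $A_m$, to $m-1$ in type $D_m$, and to $3$ in type $E_6$. Let $\eps$ be a
primitive $\ell$-th root of unity, and $\CO$ the ring of germs of holomorphic functions of
$v$ at $\eps$. Let $\fU$ be the $\CO$-algebra generated by the above generators inside
$U_v(L\fg)\otimes\operatorname{Frac}\CO$, and set $\fU_\eps=\fU/(v-\eps)$. For
$\fg=\ssl_n$, this is the fiber at $\eps$ of the RTT form of~\cite{t2}. In general, it is
the algebra of~\cite{bk}, except that there some roots of central elements are adjoined.
All modules over $\fU_\eps$ are assumed finite-dimensional. Let $Z$ be the center of
$\fU_\eps$.

\begin{Thm}\cite[Propositions 1.7, 2.3]{bk}\label{BK}
(a) $Z$ is generated by the $(\psi^\pm_{i,0})^\ell$, the $h_{i,r\ell}$, and the $\ell$-th
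powers of the real root vectors. In particular, $\be_{i,r}:=e_{i,r}^\ell$ and
$\bff_{i,r}:=f_{i,r}^\ell$ are central.

\noindent
(b) The subalgebra generated by finitely many $e_{i,r}$ lies in a finitely generated
$Z$-module.
\end{Thm}

For (b), shift the modes so that all $r\geq0$. The given elements are then real root
vectors from a finite interval of the convex order, and the ordered monomials in the root
vectors of this interval span a subalgebra.

On a $\fU_\eps$-module, the set $\{\phi\,|\,e_i[\phi]=0\}$ is a nonzero ideal, since we may
commute with $h_{i,\pm1}$. Hence $e_i[\phi]$ and $f_i[\phi]$ depend only on finite jets of
$\phi$ at finitely many points, and they make sense for any $\phi$ holomorphic near these
points. Moreover, $\psi^\pm_i(z)$ are the expansions at $\infty$ and $0$ of one rational
function $\psi_i(z)$, and~(\ref{rel ef}) reads
\begin{equation}\label{residues}
  [e_i[\phi],f_j[\phi']]=\frac{\delta_{ij}}{\eps-\eps^{-1}}
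  \sum_{z_0\in\BC^\times}\Res_{z=z_0}\phi(z)\phi'(z)\psi_i(z)\frac{dz}{z}.
\end{equation}
A point lies \emph{over} a finite set $S\subset\BC^\times$ if its $\ell$-th power is in $S$.
We write $1_S$ for the function equal to $1$ near the points over $S$ and to $0$ near all
other relevant points.

The \emph{norm} of a function or a series is $\Nm\phi=\prod_{k=0}^{\ell-1}\phi(\eps^kx)$.
It is a function of $\bx=x^\ell$, and every Laurent polynomial in $\bx$ is a norm. Define
$\be_i[\Phi]$ linearly by $\be_i[\bx^r]=\be_{i,r}$.

\begin{Lem}\label{norm}
In $\fU_\eps$, we have $e_i[\phi]^\ell=\be_i[\Nm\phi]$ and
$f_i[\phi]^\ell=\bff_i[\Nm\phi]$.
\end{Lem}

\begin{proof}
We may assume $\fg=\ssl_2$. The shuffle realization identifies the positive half of the
Lusztig form with symmetric Laurent polynomials, and the ordered monomials in the divided
powers $e_r^{(k)}$ form a basis of it~\cite[Theorems 8.5, 8.8]{t1}. Up to a unit independent
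of $\phi$, the element $e[\phi]^\ell/[\ell]!$ corresponds to $\phi(x_1)\cdots\phi(x_\ell)$.
Hence it equals $\sum_rc_re_r^{(\ell)}+u$, where $c_r\in\CO$ and $u$ is an $\CO$-combination
of products of $\ell$ generators. Multiplying by $[\ell]!$ gives
$e[\phi]^\ell=\sum_rc_r(\eps)\be_r$ in $\fU_\eps$. To find $c_r(\eps)$, set $v=\eps$ and
$x_k=\eps^{2k}x$. This kills $u$, because for every ordering of the variables one of the
factors $x_k-\eps^{-2}x_{k+1}$ ($k\in\BZ/\ell$) occurs in the shuffle product. We get
$\Nm\phi=\sum_rc_r(\eps)\bx^r$.
\end{proof}

On a module, the lemma extends to locally holomorphic $\phi$ by polynomial approximation.

\subsection{Poisson structure}
\

A lift $\tilde c\in\fU$ of $c\in Z$ defines the derivation
$\partial_c=[\tilde c,\cdot\,]/(v^{2\ell}-1)$ of $\fU_\eps$. The formula
$\{c,c'\}=\partial_cc'$ is a Poisson bracket on $Z$, independent of the lifts. Set
$\bpsi^\pm_i(\bz)=\Nm\psi^\pm_i$, where $\bz=z^\ell$.

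\begin{Lem}\label{generation}
As a Poisson algebra, $Z$ is generated by the $\be_{i,r}$, the $\bff_{i,r}$, and the
coefficients of the series $\bpsi^\pm_i$.
\end{Lem}

\begin{proof}
Let $Z'$ be the Poisson subalgebra they generate. It contains $(\psi^\pm_{i,0})^\ell$ and
$h_{i,r\ell}$. The real root vectors are translates of the $e_{j,0},f_{j,0}$ under the
extended affine braid group, which is generated by $T_i,T_{\omega_i}$ ($i\in I$),
see~\cite{b}. So it suffices to check that $T_i^{\pm1}$ and $T_{\omega_i}^{\pm1}$ preserve
$Z'$. This is clear for $T_{\omega_i}^{\pm1}$, which shift the modes up to signs.

The operator $T_i^{\pm1}$ preserves the copy of $U_v(L\ssl_2)$ attached to $i$. Hence it
preserves the center of its specialization, which maps into $Z'$ by Theorem~\ref{BK}(a)
for $\ssl_2$. It fixes $h_{j,r\ell}-\frac{[r\ell c_{ij}]}{[2r\ell]}h_{i,r\ell}$, since this
element commutes with $e_{i,0}$ and $f_{i,0}$. Finally, for $j\ne i$ it sends $y=e_{j,r}$
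either to itself or to a multiple of a $v^{\pm1}$-commutator $x'$ of $x=e_{i,0}$ and $y$. In
the latter case, multiply the $U_v(\ssl_3)$ identity
$x^{(\ell)}y^{(\ell)}=\sum_k v^{*}y^{(\ell-k)}x'^{(k)}x^{(\ell-k)}$ by $[\ell]!^2$. The terms
with $0<k<\ell$ vanish to second order at $\eps$, so $x'^\ell$ is a linear combination of
$\{x^\ell,y^\ell\}$ and $x^\ell y^\ell$.
\end{proof}

By~\cite[Lemma 2.1]{bk}, the matrices $([rc_{ij}]/[r])_{i,j}$, $r\geq1$, are invertible
over $\CO$. Hence there are unique series $\sa_i(z)\in1+z^{-1}\fU[[z^{-1}]]$ in the
$h_{j,r}$ such that (cf.~\cite{gklo,ft})
\begin{equation}\label{a series}
  \psi^+_i(z)=\psi^+_{i,0}\,\frac{\prod_{j\sim i}\sa_j(vz)}{\sa_i(z)\sa_i(v^2z)},
  \qquad\text{and then}\qquad
  \sa_i(z)e_j(w)=\Big(\frac{z-v^2w}{z-w}\Big)^{\delta_{ij}}e_j(w)\sa_i(z).
\end{equation}
Write $\ba_i(\bz)=\Nm\sa_i=\exp\sum_{r>0}\bh_{i,r}\bz^{-r}$. For $r\in\BZ$, let $\sd_{i,r}$
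be the derivation of $\fU$ that kills the $\psi$'s and sends
$e_{j,s}\mapsto\delta_{ij}e_{j,s+r\ell}$, $f_{j,s}\mapsto-\delta_{ij}f_{j,s+r\ell}$. The
$\sd_{i,r}$ span the same $Z$-module as the derivations $\partial_c$ for
$c=(\psi^+_{j,0})^\ell$ and $c=h_{j,s\ell}$. By~(\ref{a series}), we have
$\partial_{\bh_{i,r}}=-\sd_{i,r}$ for $r>0$. By Lemma~\ref{norm}, $\sd_{i,r}\be_{i,s}$ is
the derivative of $\be_i[\bx^s(1+\tau\bx^r)^\ell]$ at $\tau=0$. Also,~(\ref{rel e}) gives
$e_i[x\phi]e_i[\phi]=v^2e_i[\phi]e_i[x\phi]$. Therefore
\begin{equation}\label{brackets}
  \{\be_{i,s},\bh_{j,r}\}=\delta_{ij}\,\ell\,\be_{i,r+s},\qquad
  \{\be_i[\Phi],\be_i[\bx\Phi]\}=-\ell\,\be_i[\Phi]\,\be_i[\bx\Phi].
\end{equation}
The same formulas hold for the $\bff$'s with the opposite signs.

\subsection{Quantum coadjoint action}
\

\begin{Prop}\label{flows}
Let $\partial$ be one of $\partial_{\be_{i,r}},\partial_{\bff_{i,r}},\sd_{i,r}$, with the
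lifts $e_{i,r}^\ell,f_{i,r}^\ell$.

\noindent
(a) For any representation $\rho$, the series
$\rho_\tau=\sum_k\frac{\tau^k}{k!}\rho\circ\partial^k$ converges for all $\tau\in\BC$ to a
representation, which depends holomorphically on $(\rho,\tau)$.

\noindent
(b) Let $\CG$ be the group generated by these flows, and $M$ an irreducible module. There
are scalar series $s_i(z)\in1+z^{-1}\BC[[z^{-1}]]$ such that $A_i(z)=s_i(z)\sa_i(z)$ acts on
all the modules $gM$, $g\in\CG$, as a polynomial in $z^{-1}$ of bounded degree.
\end{Prop}

\begin{proof}
(a) On $e_{i,s}$ and $f_{i,s}$, the derivation $\sd_{i,r}$ is, up to a sign, a power of
$\operatorname{ad}(h_{i,\pm1})/[2]$. This settles its case. Now let
$\partial=\partial_{\be_{i,r}}$. Denote by $\lambda_r,\varrho_r$ the left and right
multiplications by $e_{i,r}$. Suppose that $u\in\fU$ is killed by a product of factors
$\lambda_r-v^k\varrho_r$ whose exponents $k$ are distinct modulo $\ell$. The remainder of
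$\lambda_r^\ell-\varrho_r^\ell$ modulo this product vanishes at $v=\eps$. Hence
$\partial u=Q(\lambda_r,\varrho_r)u$ for a polynomial $Q$ depending only on the product.
Since $\partial e_{i,r}=0$, we get
\begin{equation}\label{linear flow}
  \rho_\tau(u)=\exp(\tau Q(\lambda_r,\varrho_r))\,\rho(u).
\end{equation}
This applies to $e_{i,r}$, $f_{i,-r}$, $\psi^\pm_{j,0}$, $h_{j,\pm1}$, and to
$e_{j,0},f_{j,0}$ for $j\ne i$, with exponents taken from $\{0,\pm2\}$ or $\{\pm1\}$. These
elements generate $\fU_\eps$.

(b) Choose $s_i$ so that $s_i\sa_i$ fixes a common eigenvector of the $\psi$'s. This vector
generates $M$, so $s_i\sa_i$ is rational on $M$ by~(\ref{a series}). After multiplying $s_i$
by a common denominator, it is polynomial.

It remains to show that~(\ref{linear flow}) applies, with one and the same $Q$, to all
coefficients of $\sa_j(z)$. This is clear for $j\neq i$. Put
$\Xi_r=(\varrho_r-\lambda_r)(\varrho_r-v^2\lambda_r)$. By~(\ref{a series}), we have
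$z(\varrho_r-\lambda_r)\sa_i=(\varrho_{r+1}-v^2\lambda_{r+1})\sa_i$. The relation
$e_{i,r+1}e_{i,r}=v^2e_{i,r}e_{i,r+1}$ gives
\[
  (\varrho_r-v^2\lambda_r)(\varrho_{r+1}-v^2\lambda_{r+1})
  =v^2(\varrho_{r+1}-\lambda_{r+1})(\varrho_r-\lambda_r).
\]
Thus $\Xi_r\sa_i=v^2z^{-2}\,\Xi_{r+1}\sa_i$ for all $r$, which forces $\Xi_r\sa_i=0$.
\end{proof}

The group $\CG$ preserves dimensions, irreducibility, and isomorphism classes. It also acts
on central characters, since the Taylor series of $\rho_\tau|_Z$ depends only on $\rho|_Z$.
Its flows are Poisson, so they preserve the rank of the form $\chi(\{\cdot,\cdot\})$.

\subsection{Shifted highest weight modules}
\

A \emph{shifted module} is a finite-dimensional space with operators $e_{i,r},f_{i,r}$ and
commuting invertible rational functions $\psi_i(z)$, of any degree, that
satisfy~(\ref{rel e})--(\ref{rel ef}) at $v=\eps$; cf.~\cite{ft,h}. Let
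$\Psi=(\Psi_i(z))_{i\in I}$ be a tuple of rational functions. By the usual Verma module
argument, there is at most one irreducible $\BN$-graded shifted module $L(\Psi)$ with
$\deg f_{i,r}=1$, $\deg e_{i,r}=-1$, whose degree zero part is a line on which
$\psi_i(z)=\Psi_i(z)$. Multiplying $\Psi_i$ by a constant only rescales $e_i(z)$ and
$\psi_i(z)$.

We call $\Psi$ \emph{dominant} if $\Psi_i(0)=1$ and $\Nm\Psi_i$ is a polynomial for all $i$.
Let $X_{i,a}$ be the tuple with $i$-th entry $1-\eps z/a$ and all other entries $1$. Put
$Y_{i,a}=X_{i,a}/X_{i,\eps^2a}$. For finitely supported functions
$W,R\colon I\times\BC^\times\to\BZ$, set
$Y^WX^R=\prod Y_{i,a}^{W_i(a)}X_{i,a}^{R_i(a)}$. Call $W\geq0$ \emph{acyclic} if each $W_i$
vanishes somewhere on each orbit $a\eps^\BZ$. Every dominant $\Psi$ can be written as
\begin{equation}\label{presentation}
  \Psi=Y^WX^R\qquad\text{with } R\geq0 \text{ and } W\geq0\text{ acyclic}.
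\end{equation}
Indeed, choose $R$ with $\Nm X^R=\Nm\Psi$. Then $\Psi/X^R$ has degree zero on each orbit, so
it equals $Y^W$ for some $W$. We may add constants to $W$ on orbits, because
$\prod_kY_{i,\eps^ka}=1$.

\section{Cyclic quiver varieties and Kazhdan-Lusztig polynomials}\label{sec quiver}

\subsection{Cyclic quiver varieties}
\

In this section, vector spaces $V,W,R,\ldots$ are finite-dimensional and graded by
$I\times\BC^\times$, and $\Hom$ means graded maps. We use the same letter for a space and its
dimension vector, and write $|V|$ for the total dimension. Define
\[
  V[k]_i(\eps^ka)=V_i(a),\qquad \langle V,V'\rangle=\dim\Hom(V,V'),\qquad
  (CV)_i=V[1]_i+V[-1]_i-\sum_{j\sim i}V_j .
\]
Fix signs $o_{ij}=-o_{ji}$ for $i\sim j$. A \emph{$W$-framed representation} on $V$ consists
of maps $B_{ij}\colon V[1]_j\to V_i$ for $i\sim j$, $\alpha\colon W[1]\to V$, and
$\beta\colon V[1]\to W$, such that
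\[
  \mu_i:=\sum_{j\sim i}o_{ij}B_{ij}B_{ji}+\alpha_i\beta_i=0 .
\]
It is \emph{stable} if the image of $\alpha$ generates $V$ under $B$. It is \emph{costable}
if $\ker\beta$ contains no nonzero $B$-invariant subspace. Stable representations up to
isomorphism form the cyclic quiver variety $\fM(V,W)$ of~\cite{n1,n2}; we have transposed
all the maps of \emph{loc.\ cit}. It is smooth of pure dimension
$d(V,W)=\langle W[1],V\rangle+\langle V[1],W-CV\rangle$, and
\begin{equation}\label{additivity}
  d(V^0+V,W)=d(V^0,W)+d(V,W-CV^0).
\end{equation}

Let $\Pi$ be the preprojective algebra of $\fg$, which is finite-dimensional. Let $P(W)$ be
the projective $\Pi$-module generated by $W[1]$. The locus $\fL(V,W)=\{\beta=0\}$ is the
Grassmannian of quotient modules of $P(W)$ of dimension $V$, and it is homotopy equivalent
to $\fM(V,W)$. Its Betti numbers are given by an explicit algorithm, see~\cite{n2}.

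For $R\geq0$, let $\fE(V,W,R)\subset\fM(V,W\oplus R)$ be the locus $\alpha|_R=0$. It is the
total space of the vector bundle $\Hom(\CV[1],R)$ over $\fM(V,W)$, where $\CV$ is the
tautological bundle. Its dimension is
\[
  D(V)=d(V,W)+\langle V[1],R\rangle=d(V,W+R)-\langle R[1],V\rangle .
\]

\subsection{Kazhdan-Lusztig polynomials}
\

Let $\xi^V$ ($V\geq0$) be formal monomials with $\xi^V\xi^{V'}=\xi^{V+V'}$. For $W,R\geq0$,
define
\[
  \CM_t(W,R)=\sum_{V,k}\dim H^k(\fL(V,W))\;t^{\,k-D(V)}\,\xi^V .
\]
An integer-valued $W$ is called \emph{$R$-dominant} if $W+R+R[2]+\dots+R[2m]\geq0$ for some
$m$.

\begin{Thm}\label{KL}
There is a unique family of polynomials $\CL_t(W,R)\in\BZ[t^{\pm1}][\xi]$ with constant
term $1$, indexed by $R\geq0$ and $R$-dominant $W$, such that:

\noindent
(1) $\CL_t(W,R)$ is invariant under $t\mapsto t^{-1}$;

\noindent
(2) $\CL_t(W,R)=\CL_t(W+R,R[2])$;

\noindent
(3) for $W\geq0$, there are $Q_V(t)\in t^{-1}\BZ[t^{-1}]$ with
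\[
  \CM_t(W,R)=\CL_t(W,R)+\sum_{V}Q_V(t)\,\xi^V\CL_t(W-CV,R),
\]
where the sum is over all $V\neq0$ such that $W-CV$ is $R$-dominant.

\noindent
The coefficients of $Q_V$ and $\CL_t(W,R)$ are nonnegative.
\end{Thm}

These conditions form an algorithm. By (2), we may assume $W\geq0$. The coefficient of
$\xi^V$ in (3) expresses the sum of $Q_V$ and the $\xi^V$-coefficient of $\CL_t(W,R)$
through data with smaller $|V|$. A Laurent polynomial is in at most one way the sum of an
element of $t^{-1}\BZ[t^{-1}]$ and an element invariant under $t\mapsto t^{-1}$. This proves
uniqueness. By positivity, only the finitely many $V$ that occur in $\CM_t(W,R)$ have to be
considered.

\begin{proof}[Proof of existence]
We construct $\CL_t(W,R)$ as the multiplicity of a skyscraper sheaf.

\medskip
\noindent
\underline{\emph{Step 1: the sheaves}}.
Choose a basis of $\Pi$ consisting of paths. Evaluating these paths on $\alpha$ gives a
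linear map $\ev\colon P(W)\to V$ for every point of $\fE(V,W,R)$. Let $\gamma$ be any path.
Using $\mu=0$ and induction on the length, we can write $B_\gamma\alpha$ as a sum of terms
$B_{\gamma'}\alpha\,g$, where $\gamma'$ is a basis path and $g$ is a polynomial in the
components of $\beta\circ\ev$. Hence $\ev$ is surjective, and $\beta\circ\ev$ determines all
the maps $\beta B_\gamma\alpha$. These in turn determine the largest costable quotient of
the representation, and are determined by it. Consider
\[
  \pi_V=\beta\circ\ev\colon\fE(V,W,R)\to\bB_W\times H,\qquad
  \bB_W=\Hom(P(W)[1],W),\quad H=\Hom(P(W)[1],R).
\]
The map $\fM(V,W)\to\bB_W$ is projective. Indeed, it factors through the affine quotient.
The map from the latter to $\bB_W$ is finite, because it is graded with positive weights and
its fiber over $0$ is one point. Since $\fE(V,W,R)$ is a subbundle of $\fM(V,W)\times H$,
the map $\pi_V$ is projective too. By the decomposition theorem~\cite{bbd},
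\[
  \CF_V:=\pi_{V*}\underline{\BC}[D(V)]=\bigoplus_{\CS,k}\CS[-k]^{\oplus n(\CS,V,k)},
\]
where $\CS$ runs over simple perverse sheaves. Put
$\CL_\CS=\sum_{V,k}n(\CS,V,k)\,t^k\xi^V$. This polynomial is invariant under
$t\mapsto t^{-1}$ by the relative hard Lefschetz theorem. Let $\delta$ be the skyscraper at
the origin, and set $\CL(W,R)=\CL_\delta$. As $\pi_V^{-1}(0)=\fL(V,W)$, taking stalks at the
origin gives
\begin{equation}\label{stalk}
  \CM_t(W,R)=\CL(W,R)+\sum_{\CS\ne\delta}c_\CS(t)\CL_\CS,\qquad c_\CS\in t^{-1}\BN[t^{-1}].
\end{equation}

Now apply the Fourier-Sato transform along $H$, see~\cite[\S\S3.7, 10.3]{ks}. It preserves
simple perverse sheaves and commutes with proper direct images. It sends $\CF_V$ to the
complex $\widehat\CF_V$ defined in the same way from the annihilator subbundle in
$\fM(V,W)\times H^*$. Thus the simple summands of the $\widehat\CF_V$ are the transforms
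$\widehat\CS$, with the same multiplicities $\CL_\CS$. The sheaf $\widehat\delta$ is
constant on $\{0\}\times H^*$. Denote by $\iota$ the inclusion of $\{0\}\times H^*$.

\medskip
\noindent
\underline{\emph{Step 2: a local model}}.
Let $\fE^\reg(V^0)\subset\fE(V^0,W,R)$ be the open set of costable points, and assume it is
nonempty. By Step 1, it is the full preimage of its image, and the restriction $j$ of
$\pi_{V^0}$ to it is a homeomorphism onto a locally closed set. We call this set the
\emph{stratum $V^0$}. The image of $\pi_V$ is covered by the disjoint strata $V^0\leq V$.
For a smooth map $f$, let $f^\dagger$ denote $f^*$ shifted by the relative dimension. This
functor is exact for the perverse $t$-structure.

\begin{Lem}\label{local model}
The vector $W'=W+R-CV^0$ is nonnegative. Let $H'$ and $\widehat\CF'_V$ be the objects of
Step 1 for the pair $(W',R[2])$. There are a variety $\CZ$, a smooth surjection
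$q\colon\CZ\to\fE^\reg(V^0)$ with connected fibers, and a smooth map
$h\colon\CZ\to H'^*$ such that
\[
  q^\dagger j^*\CF_{V^0+V}\simeq h^\dagger\iota^*\widehat\CF'_V\qquad\text{for all } V\geq0 .
\]
If $V^0=0$, then $h$ is the restriction of a linear surjection to an open set.
\end{Lem}

\begin{proof}
Let $X\in\fE^\reg(V^0)$, viewed as a $(W\oplus R)$-framed representation. For a $\Pi$-module
$N$, consider the extensions $0\to N\to Y\to X\to0$ of framed representations with
$\beta|_N=0$. They are classified by the middle cohomology of the complex
\[
  \Hom(X,N)\to\bigoplus_{i\sim j}\Hom(X[1]_j,N_i)\oplus\Hom((W\oplus R)[1],N)\to\Hom(X[2],N).
\]
The first map is injective because $X$ is stable. The second is surjective because $X$ is
costable. So the middle cohomology is an exact functor of $N$, and it is represented by a
projective module. Evaluating on simple modules shows that $W'\geq0$ and that this module
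is $P:=P(W')$. An extension is stable if and only if its class does not come from a proper
submodule of $N$, that is, if and only if the map $P\to N$ is onto. Hence a stable extension
$Y$ of $X$ by $P$ exists, and the stable representations with largest costable quotient $X$
are exactly the $Y/K$, for a unique submodule $K\subset P$. Note that $\alpha$ maps $R[1]$
into $P\subset Y$. The quotient $Y/K$ satisfies $\alpha|_R=0$ if and only if
$K\supset\alpha(R[1])$.

Let $\CZ'$ be the variety of stable $(W\oplus R)$-framed representations on the space
$Y=V^0\oplus P$ such that $P$ is a submodule killed by $\beta$ and the quotient $X$ is
costable. Let $\CZ\subset\CZ'$ be the locus $\alpha(R[1])\subset P$. Define $q$ by taking
the quotient $X$, and put
\[
  h=\alpha|_R\in\Hom(R[1],P)=H'^* .
\]
The variety $\CZ$ is open in the vector bundle of cocycles over a $\mathrm{GL}(V^0)$-torsor
over $\fE^\reg(V^0)$, and it meets every fiber. This gives the assertions on $q$, and also
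the last assertion of the lemma.

The variety $\CZ'$ is cut out by the equation $\mu|_{V^0}=0$ in $\Hom(V^0[2],Y)$. The
partial differential of this equation with respect to $(B|_{V^0},\beta|_{V^0})$ is
surjective. Indeed, a covector that kills its image is a map $Y\to X[2]$ which commutes
with $B$ and vanishes on the image of $\alpha$. Such a map is zero, because $Y$ is stable.
Hence $\alpha\colon\CZ'\to\Hom((W\oplus R)[1],Y)$ is smooth. By projection and base change,
$h$ is smooth.

Consider the variety of pairs $(Y,K)$, where $Y\in\CZ$ and $K\subset P$ is a submodule with
$P/K$ of dimension $V$ and $K\supset h(R[1])$. It is the pullback under $h$ of the
annihilator bundle over $\fL(V,W')$. By the first paragraph, it also maps properly and
bijectively to the pullback of $\fE(V^0+V,W,R)$ under $jq$. So the two complexes agree up to
a shift, by proper base change. The shifts agree as well, since~(\ref{additivity}) gives
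$D(V^0+V)-D(V^0)=d(V,W')-\langle R[1],V\rangle$.
\end{proof}

\noindent
\underline{\emph{Step 3: comparing multiplicities}}.
Let $\CS$ be a summand whose support has its generic point in the stratum $V^0$. Then
$q^\dagger j^*\CS$ is a simple perverse sheaf, and it determines $\CS$. For any summand
$\CS_1$ with generic point in another stratum, $j^*\CS_1$ lies in strictly negative perverse
degrees, and it vanishes unless that stratum is greater than $V^0$. For a summand $\CS'$
attached to $(W',R[2])$, the complex $h^\dagger\iota^*\widehat\CS'$ lies in nonpositive
perverse degrees. Count the multiplicity of $q^\dagger j^*\CS$ in the $k$-th perverse
cohomology of both sides of Lemma~\ref{local model}, with weight $t^k\xi^{V^0+V}$. We get
\begin{equation}\label{comparison}
  \CL_\CS+\sum_{\CS_1}c_{\CS_1}(t)\CL_{\CS_1}=\xi^{V^0}\sum_{\CS'}c'_{\CS'}(t)\CL_{\CS'},
  \qquad c_{\CS_1}\in t^{-1}\BN[t^{-1}],\quad c'_{\CS'}\in\BN[t^{-1}],
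\end{equation}
where the $\CS_1$ belong to strata greater than $V^0$.

For $V^0=0$, we can say more. Here $\CS=\delta$, and $q^\dagger j^*\CS$ is constant. The
zeroth perverse cohomology of $\iota^*\widehat\CS'$ vanishes unless $\widehat\CS'$ is
supported on $\{0\}\times H'^*$. As $h$ has connected fibers and open image, such a sheaf
pulls back to a simple sheaf or to zero, and to the constant sheaf only if $\CS'=\delta$.
Therefore
\begin{equation}\label{origin}
  V^0=0\quad\Longrightarrow\quad c'_\delta=1\quad\text{and}\quad
  c'_{\CS'}\in t^{-1}\BN[t^{-1}]\ \text{ for }\CS'\neq\delta .
\end{equation}

\medskip
\noindent
\underline{\emph{Step 4: induction}}.
Let $\CI_k$ be the ideal spanned by the $\xi^V$ with $|V|>k$. We prove the following for all
$W,R\geq0$ simultaneously, by induction on $k$:
\begin{itemize}
\item[(i)$_k$] $\CL(W,R)\equiv\CL(W+R,R[2])$ modulo $\CI_k$;
\item[(ii)$_k$] for $\CS\ne\delta$, the polynomial $\CL_\CS$ is congruent modulo $\CI_k$ to
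an $\BN$-linear combination of the elements $b_V=\xi^V\CL(W-CV,R)$, where $V\neq0$ and $W-CV$
is $R$-dominant.
\end{itemize}
In (ii)$_k$, the factor $\CL(W-CV,R)$ is defined by applying $(W,R)\mapsto(W+R,R[2])$ until
the first argument is nonnegative. By (i)$_{k-1}$, the elements $b_V$ with $0<|V|\le k$ are
well defined modulo $\CI_k$. They are invariant under $t\mapsto t^{-1}$, and they are
linearly independent over $\BZ[t^{\pm1}]$, since $b_V=\xi^V+\text{higher terms}$.

The case $k=0$ is clear. For $k>0$, we prove (ii)$_k$ by descending induction on the stratum
$V^0\neq0$ of $\CS$. Apply (ii)$_{k-1}$ to the right-hand side of~(\ref{comparison}), and the
descending induction hypothesis to the $\CL_{\CS_1}$. We obtain
$\CL_\CS\equiv\sum n_V(t)b_V$, where the $n_V\in\BZ[t^{-1}]$ have nonnegative constant terms.
Since $\CL_\CS$ is invariant under $t\mapsto t^{-1}$, the $n_V$ are constants. This is
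(ii)$_k$.

Now take $V^0=0$ in~(\ref{comparison}). By~(\ref{origin}) and (ii)$_k$, the difference
$\CL(W,R)-\CL(W+R,R[2])$ is congruent to a combination of the $b_V$ with coefficients in
$t^{-1}\BZ[t^{-1}]$. It is invariant under $t\mapsto t^{-1}$, so it vanishes modulo $\CI_k$.
This is (i)$_k$.

Thus $\CL_t(W,R):=\CL(W,R)$ satisfies (1) and (2). Substituting (ii) into~(\ref{stalk}) gives
(3), with nonnegative coefficients. This completes the proof of Theorem~\ref{KL}.
\end{proof}

\begin{Rem}
For $R=0$, Theorem~\ref{KL} is due to Nakajima~\cite{n2}. The description of the fibers of
$\pi_V$ by quiver Grassmannians goes back to~\cite{l,kes}. A Fourier transform was used on
certain graded quiver varieties in~\cite{n3}.
\end{Rem}

\begin{Rem}
Let $\fg=\ssl_2$, $W=2[a]$, $R=[\eps^2a]$, where $[a]$ is the indicator function of $a$. The
varieties $\fM(V,W)$ are the Grassmannians of $\BC^2$. With $\xi=\xi^{[\eps a]}$, condition
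(3) reads
\[
  \CM_t(W,R)=1+(1+t^{-2})\xi+t^{-2}\xi^2=(1+\xi)+t^{-2}\xi\,(1+\xi).
\]
Thus $\CL_t(W,R)=1+\xi$. The last factor is $\CL_t([a]-[\eps^2a],R)=\CL_t([a],[\eps^4a])$.
\end{Rem}

\subsection{Characters of the modules $L(\Psi)$}\label{ssec characters}
\

We use the following results of Nakajima, see~\cite[\S\S7, 9, 12--14]{n1} and~\cite{n2}.
Homology means Borel-Moore homology.

$\bullet$ For $W\geq0$, equivariant $K$-theory yields a free $\CO$-module $\sM(W)$ of finite
rank with an action of the Lusztig form. Its fiber at $\eps$ is
$\bigoplus_VH_*(\fL(V,W))$. On the summand $V$, the operators $\psi_i(z)$ have the single
generalized eigenvalue $Y^{W-CV}$, up to constant factors.

$\bullet$ The image $\sL(W)$ of this fiber in $\bigoplus_VH_*(\fM(V,W))$ is the irreducible
module with Drinfeld polynomials determined by $W$.

$\bullet$ The operators $e_i[\phi]$ and $f_i[\phi]$ are given by the Hecke correspondence.
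Their kernels are fixed classes multiplied by $\phi(x)$, where $x$ is the $K$-theoretic Chern
root by which the two tautological bundles $\CV_i$ differ. The Chern roots of $\CV_i(a)$ are
$a$ plus a nilpotent class.

We also use the result of~\cite[\S9]{cp} that, for acyclic $W$, the module $\sL(W)$ remains
irreducible over $\fU_\eps$.

\begin{Thm}\label{characters}
Let $\Psi=Y^WX^R$ be as in~(\ref{presentation}). Then $L(\Psi)$ exists and decomposes as
$\bigoplus_VL(\Psi)_V$, where $L(\Psi)_V$ has generalized weight $Y^{W-CV}X^R$ up to constant
factors, and
\[
  \sum_V\dim L(\Psi)_V\;\xi^V=\CL_t(W,R)|_{t=1}.
\]
\end{Thm}

\begin{proof}
Let $p_i(z)$ be the entries of $X^R$. The space $\sL(W)$ has two structures of a shifted
module, both with $\psi_i$ replaced by $p_i\psi_i$. In $\sL'$, we replace $e_i[\phi]$ by
$e_i[p_i\phi]$. In $\sL''$, we replace $f_i[\phi]$ by $f_i[p_i\phi]$. Let $\CT$ be the
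multiplication by $\prod_i\prod_xp_i(x)$, where $x$ runs over the Chern roots of $\CV_i$
(cf.\ the Baxter operators of~\cite{fh}). By the projection formula,
\[
  \CT e_i[p_i\phi]=e_i[\phi]\CT,\qquad \CT f_i[\phi]=f_i[p_i\phi]\CT .
\]
So $\CT\colon\sL'\to\sL''$ is a homomorphism, and it fixes the highest vector. Since
$\sL(W)$ is irreducible over $\fU_\eps$, the highest vector generates $\sL'$, and its
multiples are the only vectors of $\sL''$ killed by all the $e$'s. Hence the image of $\CT$
is irreducible. After rescaling, it is $L(\Psi)$.

On $\fM(V,W)$, the class $\CT$ is a unit times the Euler class of $\Hom(\CV[1],R)$.
Therefore $\dim L(\Psi)_V$ is the rank of the natural map
\[
  H_*(\fL(V,W))\to H_*(\fE(V,W,R))\simeq H^*(\fE(V,W,R))\simeq H^*(\fL(V,W)).
\]
This is the map from the costalk of $\CF_V$ at the origin to its stalk. Its rank is the
total multiplicity of $\delta$ in $\CF_V$, see~\cite[\S8.5]{cg}.
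\end{proof}

\begin{Rem}
When $v$ is not a root of unity, characters of shifted modules can be obtained from limits
of Kirillov-Reshetikhin modules or from quiver Hecke algebras, see~\cite{h,vv}. At a root of
unity, $X_{i,a}$ is not a limit of weights $Y^W$, because $\Nm Y^W=1$ while
$\Nm X_{i,a}\neq1$.
\end{Rem}

\section{Cyclic representations}\label{sec cyclic}

\subsection{Difference operators}
\

Fix a dominant $\Psi$, written as in~(\ref{presentation}), and put $\bp_i=\Nm\Psi_i$. Assume
that $\deg\bp_i=\sum_jc_{ij}n_j$ with $n_j\in\BN$. Set $n=\sum_jn_j$. Give each index
$a\in\{1,\ldots,n\}$ a color $i(a)\in I$, so that the color $j$ occurs $n_j$ times.

Let $\sM$ be the module $\sM(W)$ with the twisted operators
\[
  e^\sM_j[\phi]=e_j[\kappa_jp_j\phi],\qquad f^\sM_j[\phi]=f_j[\phi],\qquad
  \psi^\sM_j(z)=\kappa_jp_j(z)\psi_j(z),
\]
where the units $\kappa_j\in\CO$ will be fixed below. It is a module over a shifted quantum
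affine algebra of~\cite{ft}. Up to rescaling, $L(\Psi)$ is a quotient of its fiber at $\eps$.
By the Cayley-Hamilton theorem, the series $e_j(z),f_j(z)$ are killed on $\sM$ by a monic
polynomial over $\CO$ whose constant term is a unit. Choose a finite set
$S\subset\BC^\times$ such that, at $v=\eps$, the roots of this polynomial and the poles of
$\psi^\sM_j(z)^{\pm1}$ in $\BC^\times$ lie over $S$.

Introduce variables $\eta_1,\ldots,\eta_n$, and put $y_a=\eta_a^2$, $\by_a=y_a^\ell$. Consider
the rational functions of the $\eta_a$ over $\CO$ that are regular wherever $v=\eps$ and the
$\by_a$ are distinct, nonzero, and outside $S$. Let $\CD$ be the algebra generated by these
functions and by commuting elements $D_a^{\pm1}$ with
$\eta_aD_b=v^{\delta_{ab}}D_b\eta_a$. The center of $\CD_\eps=\CD/(v-\eps)$ is the algebra of
functions on an open subset $\BT$ of the symplectic torus with coordinates
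$\eta_a^\ell,D_a^\ell$. Over each point of $\BT$, the algebra $\CD_\eps$ has a unique
irreducible module, of dimension $\ell^n$.

For an index $a$ of color $i$, define
\[
  \gamma^a_i(z)=\frac{y_a}{(z-y_a)(v^2z-y_a)},\qquad
  \gamma^a_j(z)=\frac{vz-y_a}{\eta_a}\ \ (j\sim i),\qquad
  \gamma^a_j(z)=1\ \ \text{otherwise},
\]
and $\nu_a=((v-v^{-1})(1-v^2)y_a)^{-1}$. A direct check shows that
\[
  \psi_j(z)=\gamma_j^a(z),\qquad e_j[\phi]=\delta_{ij}D_a\phi(y_a),\qquad
  f_j[\phi]=\delta_{ij}\phi(y_a)\nu_aD_a^{-1}
\]
satisfy~(\ref{rel e})--(\ref{rel ef}). The Serre relations hold trivially. This is the
simplest of the representations of~\cite{gklo,ft}.

Multiply these $n$ representations and $\sM$ using the deformed Drinfeld coproduct for
shifted algebras~\cite[\S5]{h}. The resulting operators are rational in the deformation
parameters and regular when these equal $1$, so we may specialize there. The total shift is
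zero, and $\psi^+_{j,0}\psi^-_{j,0}$ acts by $\kappa_j^2$ times a unit of $\CO$. Choose
$\kappa_j$, which is then unique up to a sign, to make this product $1$. We obtain a
homomorphism $\Theta\colon\fU\to\CD\otimes\End\sM$ with
\begin{equation}\label{Theta}
\begin{gathered}
  \psi_j(z)\mapsto\psi_j^\sM(z)\prod_a\gamma^a_j(z),\\
  e_j[\phi]\mapsto e_j^\sM\Big[\phi\prod_a\gamma^a_j\Big]+\sum_{i(a)=j}E_a\,\phi(y_a),\qquad
  f_j[\phi]\mapsto f_j^\sM[\phi]+\sum_{i(a)=j}\phi(y_a)\,F_a ,
\end{gathered}
\end{equation}
where, for $j=i(a)$,
\[
  E_a=D_a\prod_{b<a}\gamma^b_j(y_a),\qquad
  F_a=\nu_a\,\psi_j^\sM(y_a)\prod_{b>a}\gamma^b_j(y_a)\,D_a^{-1}.
\]
For $\bt\in\BT$, these formulas define a $\fU_\eps$-module $M(\Psi,\bt)$ on
$\BC^{\ell^n}\otimes L(\Psi)$. It also depends on the signs of the $\kappa_j$.

\begin{Prop}\label{family}
(a) The module $M(\Psi,\bt)$ is irreducible.

\noindent
(b) $\Theta$ induces a Poisson homomorphism $\theta\colon Z\to\BC[\BT]$. Up to shrinking
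$\BT$, it depends only on $\bp$ and the numbers $\kappa_j(\eps)^\ell$. The latter are
determined by $\bp$ up to signs, and all signs occur.

\noindent
(c) The differentials of the functions $\theta(c)$, $c\in Z$, span every cotangent space of
$\BT$. In particular, the Poisson structure has rank $2n$ at the central character of
$M(\Psi,\bt)$.
\end{Prop}

\begin{proof}
(a) Write $1_a$ for $1_{\{\by_a\}}$. A submodule is stable under $E_a=e_{i(a)}[1_a]$ and
$E_ay_a=e_{i(a)}[x1_a]$, hence under $y_a$. The $E_a$ permute the joint eigenspaces of the
$y_a$ transitively. On each eigenspace, the operators $e_j[\phi1_S]$, $f_j[\phi1_S]$,
$\psi_j(z)$ generate the irreducible action on $L(\Psi)$.

(b) Since the Lusztig form acts on $\sM(W)$, we have $\be_{j,r}=\bff_{j,r}=0$ and
$\bpsi_j^\pm=1$ on its fiber at $\eps$. Apply Lemma~\ref{norm} to $\phi1_S$ and $\phi1_a$ in
each specialization of $\CD_\eps$. Modulo $v-\eps$, this gives
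\begin{equation}\label{theta}
  \bpsi_j\mapsto\kappa_j^\ell\,\bp_j\prod_a\Nm\gamma_j^a,\qquad
  \be_{j,r}\mapsto\sum_{i(a)=j}E_a^\ell\,\by_a^r,\qquad
  \bff_{j,r}\mapsto\sum_{i(a)=j}F_a^\ell\,\by_a^r .
\end{equation}
These images lie in $\BC[\BT]$, the center of $\CD_\eps\otimes\End\sM$. They involve $\sM$
only through $\Nm\psi_j^\sM=\kappa_j^\ell\bp_j$. The elements of $Z$ with central image form
a Poisson subalgebra, on which $\Theta$ is Poisson because it is defined over $\CO$. Now use
Lemma~\ref{generation}. The last claim follows from $\bpsi_j(0)\bpsi_j(\infty)=1$ and the
oddness of $\ell$.

(c) We have $\theta(\bh_{j,r})=\mathrm{const}-\frac1r\sum_{i(a)=j}\by_a^r$. Moreover,
$E_a^\ell$ is $D_a^\ell$ times an invertible function of the $\eta$'s. The claim follows
from~(\ref{theta}) and the Vandermonde determinant.
\end{proof}

\subsection{The remaining Poisson bracket}
\

The following formula is an instance of the Frobenius isomorphism of~\cite[\S3]{bk}. We give
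a direct proof.

\begin{Lem}\label{ef bracket}
$\{\be_{i,r},\bff_{i,s}\}$ equals $\ell(\eps-\eps^{-1})^{-2\ell}$ times the coefficient of
$\bz^{-r-s}$ in $\bpsi^+_i-\bpsi^-_i$.
\end{Lem}

\begin{proof}
We may assume $\fg=\ssl_2$. First we check the formula after applying $\theta$, for $W=0$.
Put $\bu_a=E_a^\ell$ and $\bu'_a=F_a^\ell$. For $a\neq b$, relation~(\ref{rel ef}) shows that
$E_a$ and $F_b$ commute, so $\{\bu_a,\bu'_b\}=0$. Also,
$\{\bu_a,\by_b\}=-\ell\delta_{ab}\bu_a\by_a$. Write
$\theta(\bpsi)=G_a(\bz)\,\by_a/(\bz-\by_a)^2$, where $G_a$ does not depend on $\by_a$. Then
$\bu_a\bu'_a=-(\eps-\eps^{-1})^{-2\ell}G_a(\by_a)/\by_a$, and hence
\[
  \{\bu_a\by_a^r,\bu'_a\by_a^s\}
  =-\ell\,\by_a\frac{\partial}{\partial\by_a}\big(\bu_a\bu'_a\by_a^{r+s}\big)
  =\frac{\ell}{(\eps-\eps^{-1})^{2\ell}}
  \Res_{\bz=\by_a}\bz^{r+s}\,\theta(\bpsi)\frac{d\bz}{\bz}.
\]
Summing over $a$ gives the formula.

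It remains to see that the maps $\theta$ are jointly injective. By Theorem~\ref{BK}(a), an
element of $Z$ is a polynomial in the $\be_r,\bff_r$ and the coefficients of $\bpsi^\pm$ with
indices $|r|\leq k$, for some $k$. Take $n=2k+1$ and fix the $\by_a$. By varying $\bp$ and
the $D_a^\ell$, we can give generic values to the $\bu_a$, the $\bu'_a$, and the residues of
$\theta(\bpsi)$. The value $\theta(\bpsi)(\infty)$ can be either root of the resulting
equation $\bpsi(0)\bpsi(\infty)=1$. By the Vandermonde determinant, the above generators
then take a Zariski dense set of values, subject only to $\bpsi^+_0\bpsi^-_0=1$.
\end{proof}

\section{Main result}\label{sec main}

\begin{Thm}\label{Main Theorem}
Let $\chi$ be the central character of an irreducible $\fU_\eps$-module, and let $2n$ be the
rank of the form $\chi(\{\cdot,\cdot\})$. There is a tuple $\bp=(\bp_i)_{i\in I}$ of
polynomials with constant term $1$, with $\deg\bp_i=\sum_jc_{ij}n_j$ for some $n_j\in\BN$ of
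sum $n$, such that the following holds.

\noindent
(a) The irreducible modules with central character $\chi$ are labeled bijectively, as
$M_\chi(\Psi)$, by the dominant $\Psi$ with $\Nm\Psi=\bp$. Some translate $gM_\chi(\Psi)$,
$g\in\CG$, is isomorphic to a module $M(\Psi,\bt)$.

\noindent
(b) If $\Psi=Y^WX^R$ is as in~(\ref{presentation}), then
\[
  \dim M_\chi(\Psi)=\ell^{\,n}\cdot\CL_t(W,R)\big|_{t=1,\ \xi^V=1},
\]
where $\CL_t(W,R)$ is computed by the recursion of Theorem~\ref{KL}.

\noindent
(c) Every tuple $\bp$ with degrees of the above form occurs for some $\chi$.
\end{Thm}

\begin{proof}
Part (b) follows from (a) and Theorem~\ref{characters}. To prove the rest, fix an irreducible
module $M$ with central character $\chi$. We first study the generic point of the orbit
$\CG\chi$, and then the structure of a generic translate of $M$.

\medskip
\noindent
\underline{\emph{Step 1: the generic point of the orbit}}.
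Let $\fp\subset Z$ be the ideal of $\CG\chi$. It is stable under the derivations of
Proposition~\ref{flows}, so it is a Poisson ideal by Lemma~\ref{generation}. Any finitely
many elements of $\CG$ belong to one family $g(\tau)$, $\tau\in\BC^m$, of compositions of
flows. Along such a family, the elements of $Z$ are entire functions. Hence $\fp$ is prime.

Let $\CK$ be an algebraic closure of $\operatorname{Frac}(Z/\fp)$. Its Poisson center is
$\BC$. Indeed, a central fraction is constant in $\tau$ near a point of the orbit where it is
defined, hence constant on the whole orbit. The minimal polynomial of a central element of
$\CK$ has central coefficients.

By Proposition~\ref{flows}(b), the product of $\ba_i$ and a complex series is a polynomial in
$\bz^{-1}$ over $Z/\fp$. So there is a unique factorization
\[
  \ba_i=\bb_i\bw_i,\qquad \bb_i\in\BC((\bz^{-1})),
\]
where $\bw_i\in(Z/\fp)[\bz]$ is monic with all roots in $\CK\setminus\BC$. Put
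$n_i=\deg\bw_i$.

\begin{Lem}\label{generic point}
The roots of $\prod_i\bw_i$ are simple. There are complex polynomials $\bp_i$ of degree
$\sum_jc_{ij}n_j$ with $\bp_i(0)=1$ such that $\bpsi^\pm_i$ are the expansions of a
$\CK^\times$-multiple of $\bp_i\prod_j\bw_j^{-c_{ij}}$.
\end{Lem}

\begin{proof}
Let $\by_a$ be the distinct roots of $\bw_i$, with multiplicities $m_a$. They Poisson commute
with each other and with the $\bpsi^\pm_j$. We have
$\bh_{i,r}=\mathrm{const}-\frac1r\sum_am_a\by_a^r$. The first formula
in~(\ref{brackets}) and the Vandermonde determinant show that $\by_a$ commutes with
$\be_{j,s}$ for $j\neq i$, and that for some $\bu_a\in\CK$
\[
  \be_{i,s}=\sum_a\bu_a\by_a^s,\qquad
  m_a\{\be_{i,s},\by_a\}=-\ell\,\bu_a\by_a^{s+1}\qquad(s\in\BZ).
\]
In particular, $m_b\{\bu_a,\by_b\}=-\ell\delta_{ab}\bu_a\by_a$. The same holds for the
$\bff$'s, with elements $\bu'_a$ and opposite signs. No $\by_a$ is Poisson central. So, by
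Lemma~\ref{generation}, $\by_a$ is not a root of any other $\bw_j$, and one of
$\bu_a,\bu'_a$ is nonzero. By symmetry, assume $\bu_a\neq0$.

Both sides of the second formula in~(\ref{brackets}) are quadratic forms in the values
$\Phi(\by_b)$. The vectors of these values form a complex subspace that spans the whole space
over $\CK$, so the two forms coincide. The coefficients of $\Phi(\by_a)^2$ are
$-\ell m_a^{-1}\bu_a^2\by_a$ and $-\ell\bu_a^2\by_a$. Hence $m_a=1$.

Next, the sequence $r\mapsto\{\be_{i,r},\bff_{i,0}\}$ is a linear combination of the
sequences $\by_a^r$ and $r\by_a^r$. By Lemma~\ref{ef bracket}, we get
$\bw_i^2\bpsi_i^+=\bw_i^2\bpsi^-_i$. So this series is a polynomial of degree $2n_i$ with
nonzero constant term. By~(\ref{a series}), it is a multiple of $\prod_{j\sim i}\bw_j$ times
the complex series $\prod_j\bb_j^{-c_{ij}}$. The latter is therefore rational, and it has no
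poles, because the roots of the $\bw_j$ are not complex numbers. Normalizing it gives
$\bp_i$.
\end{proof}

The tuple $\bp$ depends only on $\CG\chi$. Let $s_i$ and $A_i$ be as in
Proposition~\ref{flows}(b). Then $\bb_i\Nm s_i$ is a complex Laurent polynomial. The series
$\sigma_i=s_i(z)s_i(\eps^2z)/\prod_{j\sim i}s_j(\eps z)$ is rational, because
\begin{equation}\label{psi via A}
  \psi_i(z)=\psi^+_{i,0}\,\sigma_i(z)\,
  \frac{\prod_{j\sim i}A_j(\eps z)}{A_i(z)A_i(\eps^2z)} .
\end{equation}
Call a finite set $S\subset\BC^\times$ \emph{adapted} to $M$ if, for some choice of the
$s_i$, it contains the nonzero roots of all $\bb_i\Nm s_i$, and the nonzero zeros and poles of
all $\sigma_i$ lie over it. Call $g\in\CG$ \emph{good} for $S$ if the roots of
$\prod_i\bw_i$ at $g\chi$ are simple, nonzero, and outside $S$. This is the nonvanishing of a
nonzero element of $Z/\fp$, so good elements exist.

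\medskip
\noindent
\underline{\emph{Step 2: modules in good position}}.
Assume that the id element of $\CG$ is good for a set $S$ adapted to $M$. From now on, $\by_a$
are the complex roots of $\prod_i\bw_i$ at $\chi$, and $i(a)$ are their colors. Let
$\CC\subset\End M$ be the commutative algebra generated by the $\psi$'s.

The polynomial $A_i\in\CC[z^{-1}]$ has the scalar norm $\bw_i\bb_i\Nm s_i$. By Hensel's lemma,
\[
  A_i(z)=A_i^\circ(z)\prod_{i(a)=i}(1-y_a/z),\qquad y_a\in\CC,\quad y_a^\ell=\by_a ,
\]
where the nonzero roots of the eigenvalues of $A_i^\circ$ lie over $S$. Clear the denominator
in~(\ref{a series}) and set $z=w$. This gives $e_i(w)A_i(w)=0$, and likewise
$A_i(w)f_i(w)=0$. Hence
\[
  e_i[\phi]=e_i^\circ[\phi]+\sum_{i(a)=i}E_a\,\phi(y_a),\qquad
  f_i[\phi]=f_i^\circ[\phi]+\sum_{i(a)=i}\phi(y_a)\,F_a,
\]
where $e^\circ_i[\phi]=e_i[\phi1_S]$ and $E_a=e_{i(a)}[1_a]$, and similarly for $f^\circ_i$
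and $F_a$. The operator $y_a$ is the integral of $z\,d\log A_{i(a)}/(2\pi\sqrt{-1})$ around
the points over $\by_a$. So~(\ref{a series}) shows that $y_a$ commutes with the $e^\circ_j$
and $f^\circ_j$, and that
\begin{equation}\label{torus 1}
  y_aE_b=\eps^{2\delta_{ab}}E_by_a,\qquad F_by_a=\eps^{2\delta_{ab}}y_aF_b .
\end{equation}
Localizing~(\ref{rel e}) and~(\ref{residues}), we get, for $a\neq b$ and $c=c_{i(a)i(b)}$,
\begin{equation}\label{torus 2}
  E_aE_b\,(y_a-\eps^cy_b)=E_bE_a\,(\eps^cy_a-y_b),\qquad
  F_aE_a=\frac{-1}{\eps-\eps^{-1}}\Res_{z=y_a}\psi_{i(a)}(z)\frac{dz}{z}.
\end{equation}
By~(\ref{psi via A}), this residue is an invertible element of $\CC$. So $E_a$ is invertible.
By Lemma~\ref{norm}, $E_a^\ell=\be_{i(a)}[1_a]$ is a scalar determined by $\chi$.

Call a vector \emph{singular} if it is killed by all the $e^\circ_i[\phi]$.

\begin{Lem}\label{good position}
(a) The space of singular vectors has a basis $E_1^{k_1}\cdots E_n^{k_n}m$, $0\leq k_a<\ell$,
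where $m$ is an eigenvector of $\CC$ and $n=\sum_in_i$.

\noindent
(b) Up to isomorphism, $M$ is determined by the colored points $\by_a$, the scalars
$E_a^\ell$, and the eigenvalues of the $\psi_i(z)$ on $m$.
\end{Lem}

\begin{proof}
We first construct an operator $\Gamma$ on $M$ such that
\begin{equation}\label{Gamma}
  [\Gamma,e_i[\phi]]=e_i^\circ[\phi],\qquad [\Gamma,f_i[\phi]]=-f^\circ_i[\phi],\qquad
  [\Gamma,\CC]=0 .
\end{equation}
Choose a polynomial $\Phi=\sum_{r>0}\Phi_r\bx^r$ that vanishes at all the $\by_a$ and equals
$1$ to high order at the points of $S$. The derivation $\sd=\sum_{i,r}\Phi_r\sd_{i,r}$
produces on $M$ the right-hand sides of~(\ref{Gamma}). For $c\in Z$, the series
$\sum_r\chi(\{c,\bh_{i,r}\})\bz^{-r}$ equals $\chi(\{c,\bw_i\})/\chi(\bw_i)$. So its
coefficients are combinations of the $\by_a^r$. Since $\sd_{i,r}=-\partial_{\bh_{i,r}}$, it
follows that $\chi(\sd c)=0$.

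Therefore $\sd$ preserves the ideal $J\subset\fU_\eps$ generated by $\ker\chi$, by those
$e_i[\phi]$ and $f_i[\phi]$ that vanish on $M$, and by the annihilator of $M$ in the
subalgebra generated by the $\psi$'s. By Theorem~\ref{BK}(b) and the triangular
decomposition, $\fU_\eps/J$ is finite-dimensional. A derivation of a finite-dimensional
complex algebra preserves each maximal ideal. So $\sd$ descends to $\End M$, where it is
inner. This gives $\Gamma$.

(a) The operators $e_i^\circ$ raise the eigenvalues of $\Gamma$ by $1$, so nonzero singular
vectors exist. By~(\ref{rel e}), the singular space is stable under $\CC$ and the $E_a$. It
is also stable under $\Gamma$. Take a common eigenvector $m$ of $\CC$ and $\Gamma$ in it, and
let $M_0$ be the span of the vectors listed in (a). They are independent by~(\ref{torus 1}).
By~(\ref{torus 2}), the space $M_0$ is stable under $\CC$, all $e_i[\phi]$, and all $F_a$.
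Hence $M$ is the sum of $M_0$ and the images of $M_0$ under words in the $F_a$ and
$f_i^\circ[\phi]$ containing at least one $f^\circ_i[\phi]$. So $M_0$ is the whole
generalized eigenspace of $\Gamma$ for the top eigenvalue. This holds for every choice of
$m$, so $M_0$ is the whole singular space.

(b) Let $M_1,M_2$ have the same data, with vectors $m_1,m_2$. Normalize the operators
$\Gamma$ to kill these vectors. Apply the preceding argument to $(m_1,m_2)\in M_1\oplus M_2$.
The structure constants in~(\ref{torus 1}) and~(\ref{torus 2}) are the same for both modules.
So the submodule generated by $(m_1,m_2)$ has a top $\Gamma$-eigenspace of dimension $\ell^n$,
rather than $2\ell^n$. It is therefore the graph of an isomorphism.
\end{proof}

Let $\eta_a^2$ be the eigenvalue of $y_a$ on $m$. By~(\ref{psi via A}), the eigenvalue of
$\psi_i(z)$ on $m$ is a constant multiple of $\Psi_i(z)\prod_a\gamma^a_i(z)$. Here
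$\Psi_i(0)=1$, and the zeros and poles of $\Psi_i$ lie over $S$. Taking norms and using
Lemma~\ref{generic point}, we get $\Nm\Psi=\bp$. So $\Psi$ is dominant. By
Lemma~\ref{good position}(a), it does not depend on $m$. We call it the \emph{label} of $M$.

\medskip
\noindent
\underline{\emph{Step 3: the label is constant along the orbit}}.
Return to an arbitrary $M$, with an adapted set $S$. For good $g$, the label of $gM$ is
determined by $\sigma_i$ and the eigenvalues of the $A^\circ_i$ on $m$. These eigenvalues are
polynomials with a fixed norm, so only finitely many labels occur. In a family $g(\tau)$, the
good parameters form the complement of an analytic hypersurface, which is connected. The set
of good $\tau$ with a given label is closed in it. Indeed, singular vectors are defined by
the equations $e_i[\phi\,\bw_i(x^\ell)]m=0$, which are continuous in $\tau$, and a limit of
unit singular eigenvectors is again one. Hence the label is the same for all good $g$. Any two
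adapted sets have a common good element. So the label is an invariant of $M$, constant on its
$\CG$-orbit.

\medskip
\noindent
\underline{\emph{Step 4: comparison with the modules $M(\Psi,\bt)$}}.
Let $\Psi$ be as in Section~\ref{sec cyclic}. Consider the central character of
$M(\Psi,\bt)$. An element $c\in Z$ vanishes on its orbit if and only if all iterated
Hamiltonian derivatives of $c$ vanish at this character. By Proposition~\ref{family}(c),
this means that $\theta(c)=0$. So for this orbit, the roots of the $\bw_i$ are the coordinate
functions $\by_a$, and the tuple of Lemma~\ref{generic point} is $\Nm\Psi$. This proves
part (c) of the theorem. Note that $n_j\geq0$ is all that the construction requires.

On $M(\Psi,\bt)$, the series $\sa_i$ is the product of $\prod_{i(a)=i}(1-y_a/z)$ and the
analogous series on $L(\Psi)$. The latter becomes polynomial after multiplication by a scalar
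series, as in Proposition~\ref{flows}(b). So there is a finite set $S(\Psi)$ which can be
used in Section~\ref{sec cyclic} and is adapted to all $M(\Psi,\bt)$. When the $\by_a$ avoid
$S(\Psi)$, the module $M(\Psi,\bt)$ is in good position, and its label is $\Psi$.

Now let $M$ have the label $\Psi$, and let $g$ be good for $S\cup S(\Psi)$. The eigenvalue of
$\psi_i(z)$ on $m\in gM$ is determined by $\Psi$ and the $\eta_a$ up to a sign, because
$\psi^+_{i,0}\psi^-_{i,0}=1$. Choose the signs of the $\kappa_i$ to match it, and choose the
$D_a^\ell$ to match the scalars $E_a^\ell$. By Lemma~\ref{good position}(b), we get
$gM\simeq M(\Psi,\bt)$. By Proposition~\ref{family}(c), the rank of the Poisson structure at
$\chi$ is $2\sum_in_i$.

Suppose that $M_1,M_2$ have the same central character and the same label. Choose $g$ good for
both, and choose singular eigenvectors with the same eigenvalues of the $y_a$. The eigenvalues
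of $\psi_i(z)$ on them agree up to a sign. The sign is $+$, because $\ell$ is odd and
$(\psi^+_{i,0})^\ell$ is central. By Lemma~\ref{good position}(b), $M_1\simeq M_2$.

Finally, let $\Psi'$ be any dominant weight with $\Nm\Psi'=\bp$. Choose $g$ good for
$S\cup S(\Psi)\cup S(\Psi')$, so that $gM\simeq M(\Psi,\bt)$. By Proposition~\ref{family}(b),
for suitable signs the module $M(\Psi',\bt)$ has the central character $g\chi$. Then
$g^{-1}M(\Psi',\bt)$ has the central character $\chi$ and the label $\Psi'$. This completes
the proof of Theorem~\ref{Main Theorem}.
\end{proof}

\begin{Rem}
The proof gives more than the dimension. By~(\ref{Theta}) and Theorem~\ref{characters}, the
polynomial $\CL_1(W,R)$ determines the joint spectrum of the $\psi_i(z)$, with
multiplicities, on a generic translate of $M_\chi(\Psi)$.
\end{Rem}

\begin{Rem}
For the trivial central character, we have $\bp=1$ and $R=0$, and Theorem~\ref{Main Theorem}
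reduces to the results of~\cite{cp,n2}. The modules with a highest weight vector and diagonal
central character were classified in~\cite[Theorem 6.3]{bk}, without a formula for their
dimensions. Cyclic representations for $\ssl_n$ were studied in~\cite{ta}. The factor $\ell^n$
is the loop counterpart of the factor in the conjecture of~\cite{dckp} for $U_\eps(\fg)$, for
which see~\cite{s}.
\end{Rem}

\end{document}
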